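\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm, mathtools, enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\brak}[1]{\langle #1 \rangle}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\vv}{\brak{v}}
\newcommand{\uu}{\brak{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hin}{h_{\rm in}}
\newcommand{\fin}{f_{\rm in}}
\renewcommand{\Re}{\operatorname{Re}}
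\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The Lenard--Balescu equation with Coulomb interaction]{Global classical solutions to the Lenard--Balescu equation with Coulomb interaction near equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the spatially homogeneous Lenard--Balescu equation with Coulomb interaction, which describes collisions in a plasma with dynamical screening. Its diffusion coefficient contains the quotient of a marginal of the solution by the derivative of that marginal, and can be infinite for data arbitrarily close to the Maxwellian $\mu$ in the usual norms. Using a polynomial barrier, we propagate smallness of the relative perturbation $f/\mu-1$, which keeps this quotient under control for all time. We deduce that small relative perturbations of $\mu$ with the same mass, momentum, and energy generate unique global classical solutions, which return to $\mu$ at the rate $\exp(-c(t\log t)^{2/3})$. No symmetry is assumed and small wavenumbers are not cut off. This solves a problem left open by Strain and by Duerinckx and Winter, for which even local existence was unknown. The same estimates give local existence and uniqueness for large data with a Maxwellian tail.
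\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Lenard--Balescu (LB) equation with \emph{Coulomb} interaction, the kinetic equation for a homogeneous plasma in which each collision is screened by the remaining particles. It differs from the Landau equation in that the screening is determined by the solution. Physically, fast particles emit and absorb plasma waves, and the level of these waves is set by a balance between emission and Landau damping. Mathematically, let $F(e,\cdot)$ be the marginal of the density $f$ in a direction $e\in\Sp$. At a velocity $v$ for which $u=e\cdot v$ is large, the diffusion in the direction $e$ has the coefficient
\begin{equation}\label{e.balance}\tag{Wave Balance}
    W(e,u)\approx \frac{F(e,u)}{u^2\abs{\partial_uF(e,u)}}.
\end{equation}

Our main result, Theorem~\ref{t.global} below, constructs global classical solutions near the Maxwellian
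\[
    \mu(v)\coloneqq(2\pi)^{-3/2}e^{-\abs v^2/2}.
\]
Closeness to $\mu$ in the customary sense says nothing about \eqref{e.balance}. The numerator and denominator are both exponentially small, and an exponentially small perturbation can make the denominator vanish on an open set; see Remark~\ref{r.necessity}. One has to control the \emph{relative} perturbation $h=f/\mu-1$, at all velocities and for all times. The relevant linear estimate is Theorem~\ref{t.linear}.

The sign used in this estimate is suggested by the work of Golding and Henderson on the Landau--Fermi--Dirac equation~\cite{GH} and by their work with Silvestre~\cite{GHS}. They evaluate the collision operator against a polynomial barrier. The contribution of slow particles is too large to be estimated, but it has a favorable sign. For the Coulomb potential, what remains is exactly of the size allowed by scaling. We show that the LB operator has the same structure, with slow waves in place of slow particles, and that the signed contribution exceeds all the others by a logarithm. By duality, this controls $f/\mu$.

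\subsection{The Lenard--Balescu Equation}

The unknown is a density $f(t,v)\ge0$, with $t\ge0$ and $v\in\R^3$, and the Cauchy problem is
\begin{equation}\label{e.LB}\tag{LB}
    \partial_tf=\nabla\cdot\int_{\R^3}\mathbf B[f](v,v_*)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\dd v_*,
    \qquad f(0)=\fin.
\end{equation}
The kernel and the dielectric function are
\[
    \mathbf B[f]\coloneqq\int_{\abs k\le k_0}\frac{k\otimes k}{\abs k^4}\,\frac{\delta(k\cdot(v-v_*))}{\abs{\epsilon(k,k\cdot v)}^2}\dd k,
    \qquad
    \epsilon(k,k\cdot v)\coloneqq1+\frac1{\abs k^2}\int_{\R^3}\frac{k\cdot\nabla f(v_*)}{k\cdot(v-v_*)-i0}\dd v_*.
\]
The cutoff $k_0\in(0,\infty)$ at large wavenumbers is part of the model, as in~\cite{Lenard,Strain}, and is arbitrary. A change of units, which only alters $k_0$, removes the physical constants and turns any given Maxwellian into $\mu$.

Let $\Sigma\coloneqq\Sp\times\R$. The Radon transform, its adjoint, and the Cauchy transform are
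\[
    \cR f(e,u)\coloneqq\int_{e^\perp}f(ue+z)\dd z,\qquad
    \cR^*\Psi(v)\coloneqq\int_{\Sp}\Psi(e,e\cdot v)\dd e,\qquad
    \cC\Psi(e,u)\coloneqq\int_\R\frac{\Psi(e,y)}{u-y-i0}\dd y.
\]
A prime denotes $\partial_u$, and $\partial_e\coloneqq e\cdot\nabla_v$. Under an integral over $\Sp$ at fixed $v$, the letter $u$ stands for $e\cdot v$. Set
\[
    F\coloneqq\cR f,\qquad \chi\coloneqq\cC F',\qquad
    \cK(z)\coloneqq\int_0^{k_0}\frac{k^3\dd k}{\abs{k^2+z}^2},\qquad W\coloneqq F\,\cK(\chi).
\]
Then $\epsilon=1+\abs k^{-2}\chi$ and $\Im\chi=\pi F'$. In polar coordinates for $k$, equation \eqref{e.LB} reads
\begin{equation}\label{e.polar}
    \partial_tf=\nabla\cdot\int_{\Sp}e\,\cK(\chi)\,(F\,\partial_ef-F'f)\dd e.
\end{equation}
Replacing $\cK$ by a constant gives the Landau--Coulomb equation.

\begin{definition}
A density $f$ is \emph{nonresonant} if $\chi(e,u)\notin[-k_0^2,0]$ for every $(e,u)\in\Sigma$. A function $h$ is \emph{balanced} if $\int(1,v,\abs v^2)\,h\,\mu\dd v=0$.
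\end{definition}

Nonresonance is a Penrose-type condition. It says exactly that $\cK(\chi)$ is finite everywhere.

Now write $f=\mu g$ and $g=1+h$. With $\mu_1(u)\coloneqq(2\pi)^{-1/2}e^{-u^2/2}$, define the Gaussian planar average and its logarithm by
\[
    \bar g(e,u)\coloneqq\frac{\cR(\mu g)}{\mu_1}=\frac1{2\pi}\int_{e^\perp}g(ue+z)\,e^{-\abs z^2/2}\dd z,\qquad q\coloneqq\log\bar g.
\]
Since $F'=(q'-u)F$, equation \eqref{e.polar} becomes $\partial_th=\cQ(h)$, where
\begin{equation}\label{e.Q}
\begin{split}
    \cQ(h)&\coloneqq(\nabla-v)\cdot\int_{\Sp}e\,W(\partial_eg-g\,q')\dd e\\
    &=\cA(W,h)-\cB(uW+Wq',h)+(1+h)\Gamma,
\end{split}
\end{equation}
and
\[
    \cA(\Psi,h)\coloneqq\nabla\cdot\big(\cR^*(\Psi\,e\otimes e)\nabla h\big),\qquad
    \cB(\Psi,h)\coloneqq\cR^*(\Psi e)\cdot\nabla h,\qquad
    \Gamma\coloneqq\cR^*\big[(u-\partial_u)(Wq')\big].
\]
Let $W_0$ be the coefficient $W$ for $f=\mu$, and let $\sigma\coloneqq\cR^*(W_0\,e\otimes e)$. The linearization of $\cQ$ at $0$ is
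\begin{equation}\label{e.L}
    Lh\coloneqq L_0h+\cT\bar h,\qquad
    L_0h\coloneqq(\nabla-v)\cdot(\sigma\nabla h),\qquad
    \cT\Psi\coloneqq\cR^*\big[(u-\partial_u)(W_0\Psi')\big].
\end{equation}
Both $\cQ(h)$ and $Lh$ are balanced. Indeed, if $p$ is one of $1,v_i,\abs v^2$, then $\partial_ep$ is constant on the planes $\{e\cdot v=u\}$, while $\partial_eg-gq'$ and $\partial_eh-\bar h'$ have zero Gaussian average on those planes.

\subsubsection{Previous Work on \eqref{e.LB}}

The equation was derived by Lenard~\cite{Lenard} and Balescu~\cite{Balescu} in 1960. For the Coulomb interaction, the mathematical literature deals with the linearized equation. Merchant and Liboff~\cite{ML} studied its spectrum. Strain~\cite{Strain} found that $\mathbf B[\mu]$ grows like $e^{\abs v^2/2}$ in certain directions, computed the asymptotics of $\sigma$, and proved that $L$ is coercive. He deduced linear decay in $L^2(\mu)$ at rates up to $\exp(-ct^{2/3})$, and proposed the construction of small classical solutions to the nonlinear equation as the next step.

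The nonlinear theory has been developed for \emph{smooth, integrable} potentials. For those, the dielectric function is bounded away from zero near $\mu$, so the kernel is comparable to the Landau kernel and \eqref{e.balance} does not arise. In that setting, Duerinckx and Winter~\cite{DW} proved global well-posedness and relaxation near equilibrium, as well as local well-posedness away from it, building on Guo's energy method~\cite{Guo}. Le Bihan~\cite{LeBihan} treated a quantum version, and Jung and Nguyen~\cite{JN} recently treated the inhomogeneous equation on the torus. Duerinckx and Winter point out in~\cite[Section~1]{DW} that, for the Coulomb interaction, even local well-posedness near a Maxwellian is open. We know of no later work that resolves this question. Theorems~\ref{t.global} and~\ref{t.local} are Coulomb counterparts of their three results.

\subsection{Main results}

Fix an integer $s\ge5$ and a number $m\in(1,2)$ for the whole paper, and put
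\[
    \eta\coloneqq\frac{2-m}6,\qquad b_0(v)\coloneqq\vv^{-m},\qquad\vv\coloneqq(1+\abs v^2)^{1/2}.
\]
Let $\Omega\coloneqq v\times\nabla$ be the rotation fields. For multi-indices $\alpha=(\beta,\gamma)$, write $Z^\alpha\coloneqq\partial^\beta\Omega^\gamma$. We measure relative perturbations in the space $X^s$ with norm
\[
    \norm h_{X^s}^2\coloneqq\sum_{\abs\alpha\le s}\int_{\R^3}\abs{Z^\alpha h}^2\vv^{-m}\dd v.
\]
If $\abs{\nabla^jh}\lesssim\vv^{-a-j}$ for $j\le s$ and some $a>\frac12$, then $h\in X^s$ for $m$ close to $2$. We denote by $V^s$ the space obtained by adding $\sigma\nabla Z^\alpha h\cdot\nabla Z^\alpha h$ to $\abs{Z^\alpha h}^2$ in the integrand.

\begin{definition}\label{d.solution}
A \emph{regular solution} on $[0,T]$ is a classical solution $f=\mu(1+h)$ of \eqref{e.LB} that is positive and nonresonant, conserves mass, momentum, and energy, and satisfies $h\in C([0,T];X^s)\cap L^2(0,T;V^s)$.
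\end{definition}

\subsubsection{Propagation of the Maxwellian Tail}

The first result says that the linearized flow keeps $f/\mu$ uniformly close to $1$.

\begin{theorem}\label{t.linear}
Let $\hin\in X^s$ be balanced. The solution of $\partial_th=Lh$ with $h(0)=\hin$ satisfies, for all $t\ge0$,
\[
    \norm{h(t)}_{X^s}\le C(1+t)^{\eta/2}\norm{\hin}_{X^s}
    \qquad\text{and}\qquad
    \norm{h(t)}_{L^\infty}\le C(1+t)^{-\eta/2}\norm{\hin}_{X^s}.
\]
Here $C$ depends only on $s$, $m$, and $k_0$.
\end{theorem}

The estimates of~\cite{Strain} bound $\mu^{\theta}h$ in $L^2$ for $\theta>0$. The nonlinear problem requires the endpoint $\theta=0$, where the Gaussian weight gives no help.

The proof is a weighted energy estimate, which differs from the barrier estimate of~\cite{GH} in two ways. First, it is in dual form. The adjoint of $L_0$ with respect to Lebesgue measure is the collision operator with coefficients frozen at $\mu$,
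\begin{equation}\label{e.Q0}
    Q_0b\coloneqq\nabla\cdot\big(\sigma(\nabla b+vb)\big).
\end{equation}
An upper bound for $Q_0b$ is what one would use at a contact point between a density and a barrier $b$. The same bound controls $\int h^2b\dd v$. We work with this integrated form because we gain a derivative in $\cT$ through Plancherel's identity.

Second, we keep the signed contribution instead of discarding it. Since $W_0\approx\uu^{-3}$, every dyadic range of phase velocities $1\le\abs u\le\abs v$ contributes about $-\vv^{-3}b$ to $Q_0b$. The total is a damping at the rate $\vv^{-3}\log\vv$. All other terms, including the nonlocal operator $\cT$, act at the rate $\vv^{-3}$ given by scaling. They are therefore absorbed outside a compact set, and on that set coercivity in $L^2(\mu)$ takes over.

The logarithm in $\sigma$ was found by Strain~\cite{Strain}. Combining dissipativity for a polynomial weight with coercivity in $L^2(\mu)$ is familiar from the work of Gualdani, Mischler, and Mouhot~\cite{GMM} and of Carrapatoso and Mischler~\cite{CM}, where it enlarges the class of admissible tails. Here it serves to shrink that class. Pointwise bounds are recovered from the rotation fields, as in Klainerman's method~\cite{Klainerman}.

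\subsubsection{Global-in-Time Classical Solutions}

The main result is the following.

\begin{theorem}\label{t.global}
There are $\eps_0,c,C>0$, depending only on $s$, $m$, and $k_0$, with the following property. If $\hin$ is balanced and $\eps\coloneqq\norm{\hin}_{X^s}\le\eps_0$, then \eqref{e.LB} with $\fin=\mu(1+\hin)$ has a unique regular solution on $[0,T]$ for every $T>0$. For all $t\ge0$ and $v\in\R^3$,
\begin{equation}\label{e.pointwise}
    \abs{f(t,v)-\mu(v)}\le C\eps(1+t)^{-\eta/2}\mu(v),
\end{equation}
and
\begin{equation}\label{e.rate}
    \int_{\R^3}\frac{\abs{f(t)-\mu}^2}\mu\dd v\le C\eps^2\exp\Big(-c\big(t\log(2+t)\big)^{2/3}\Big).
\end{equation}
\end{theorem}

The rate in \eqref{e.rate} is faster, by the logarithm, than the linear rates in~\cite{Strain} and the rates for smooth potentials in~\cite{DW}. The theorem covers, for instance, all small, smooth, compactly supported, balanced perturbations. Balance is a true hypothesis here and not a normalization, because the ratio of two distinct Maxwellians does not belong to $1+X^s$. We do not treat the long-time behavior of data whose tail follows a Maxwellian other than their equilibrium.

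\begin{remark}\label{r.necessity}
Smallness of $\mu^{-\theta}(\fin-\mu)$ cannot suffice for any $\theta<1$. Let $f_R\coloneqq\mu\,(1-\psi(\abs v-R))$, where $\psi\in C_c^\infty((-2,2);[0,1])$ equals $1$ on $[-1,1]$. Then $\mu^{-\theta}(f_R-\mu)\to0$ in the Schwartz class as $R\to\infty$. Since $f_R$ is radial, $F'(e,u)=-2\pi uf_R(ue)$ vanishes for $\abs{u-R}\le1$, while $F>0$. On this interval $\chi$ is real, and it equals $-u^{-2}+O(R^{-4})$ by \eqref{e.chi0} below. Hence $W=+\infty$ there when $R$ is large. The moments of $f_R$ can be corrected by an exponentially small radial term supported in $B_1$ without changing this conclusion.
\end{remark}

\subsubsection{Local-in-Time Solutions for Large Data}

For short times, neither smallness nor balance is needed.

\begin{theorem}\label{t.local}
Let $\hin\in X^{s+3}$, and suppose that $\fin=\mu(1+\hin)$ is positive and nonresonant. Then there is $T>0$ such that \eqref{e.LB} has a unique regular solution on $[0,T]$.
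\end{theorem}

The three additional derivatives let us freeze the coefficients at the initial time. We have not tried to optimize them.

\subsection{Notation}

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants may depend on $s$, $m$, and $k_0$, and on the reference density in Lemma~\ref{l.W} and Section~\ref{s.local}. Outside the appendix, they never depend on time. For $y\in\R^3$, set $\abs y_\sigma^2\coloneqq\sigma y\cdot y$ and $\abs y_{\sigma^{-1}}^2\coloneqq\sigma^{-1}y\cdot y$. We also write $\abs{Zh}\coloneqq\abs{\nabla h}+\abs{\Omega h}$.

On $\Sigma$, the rotation fields act on $e$. We write $D^\alpha\coloneqq\partial_u^j\Omega^\gamma$ for $\alpha=(j,\gamma)$, and $C_b^s(\Sigma)$ for the functions with $D^\alpha\Psi$ bounded and continuous for $\abs\alpha\le s$. A radial function $w$ on $\R^3$ is also regarded as the function $w(\abs u)$ on $\Sigma$. For such $w>0$, let
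\[
    \norm h_{j,w}^2\coloneqq\sum_{\abs\alpha\le j}\int_{\R^3}\abs{Z^\alpha h}^2w\dd v,
    \qquad
    \abs\Psi_{j,w}^2\coloneqq\sum_{\abs\alpha\le j}\int_\Sigma\abs{D^\alpha\Psi}^2\uu^2w\dd u\dd e.
\]
Thus $\norm\cdot_{X^s}=\norm\cdot_{s,b_0}$. The fields $\partial_i,\Omega_i$ span a Lie algebra in which the $\partial_i$ span an ideal. Reordering the fields therefore gives equivalent norms, and $\norm{\nabla h}_{j,w}\approx\sum_{\abs\alpha\le j}\norm{\nabla Z^\alpha h}_{0,w}$. We call $w$ \emph{tempered} if, for some $C$,
\[
    w(r_1)\le C\left(\frac{\brak{r_1}}{\brak{r_2}}+\frac{\brak{r_2}}{\brak{r_1}}\right)^Cw(r_2)\qquad\text{for all }r_1,r_2\ge0.
\]
Every weight used below, apart from the Gaussians, is tempered with a constant independent of time.

\subsection{Organization of the paper}

Section~\ref{s.prelim} contains estimates for planar averages and for the coefficient $W$. Section~\ref{s.linear} contains the barrier argument and the proof of Theorem~\ref{t.linear}. Theorem~\ref{t.global} is proved in Section~\ref{s.global}, and Theorem~\ref{t.local} in Section~\ref{s.local}. Appendix~\ref{a.linear} covers the solvability of the linear problems.

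\section{Preliminaries}\label{s.prelim}

\subsection{Planar averages}

The maps $\cR^*$ and $h\mapsto\bar h$ commute with rotations, so
\begin{equation}\label{e.commute}
    \partial^\beta\Omega^\gamma\cR^*\Psi=\cR^*\big(e^\beta\partial_u^{\abs\beta}\Omega^\gamma\Psi\big),
    \qquad
    \partial_u^j\Omega^\gamma\bar h=\overline{\partial_e^j\Omega^\gamma h}.
\end{equation}
For the same reason, $\cA$ obeys the Leibniz rules
\begin{equation}\label{e.Leibniz}
    \Omega_i\cA(\Psi,h)=\cA(\Omega_i\Psi,h)+\cA(\Psi,\Omega_ih),\qquad
    \partial_i\cA(\Psi,h)=\cA(e_i\Psi',h)+\cA(\Psi,\partial_ih),
\end{equation}
and so does $\cB$. The Fourier transform of $\cR\psi(e,\cdot)$ is $\rho\mapsto\hat\psi(\rho e)$, which gives the Plancherel identity
\begin{equation}\label{e.Plancherel}
    \int_\Sigma\abs{(\cR\psi)'}^2\dd u\dd e=8\pi^2\int_{\R^3}\psi^2\dd v.
\end{equation}
If $\Psi$ does not depend on $e$, then $\cR^*\Psi(v)=2\pi\int_{-1}^1\Psi(\theta\abs v)\dd\theta$. By direct integration,
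\begin{equation}\label{e.scaling}
    \cR^*\uu^{-a}\lesssim\vv^{-\min(a,1)}\quad(a\ge0,\ a\ne1),
    \qquad
    \cR\vv^{-a}=\frac{2\pi}{a-2}\uu^{2-a}\quad(a>2).
\end{equation}

\begin{lemma}\label{l.average}
Let $w$ be tempered and $j\ge0$. Then
\begin{equation}\label{e.Sobolev}
    \sup_{\R^3}\,\vv w^{1/2}\abs h\lesssim\norm h_{2,w},\qquad
    \sup_\Sigma\,\uu w^{1/2}\abs\Psi\lesssim\abs\Psi_{2,w},
\end{equation}
and
\begin{equation}\label{e.average}
    |\bar h|_{j,w}\lesssim\norm h_{j,w},\qquad|\bar h'|_{j,w}\lesssim\norm{\nabla h}_{j,w}.
\end{equation}
\end{lemma}

\begin{proof}
For $r\ge1$, polar coordinates identify the shell $\{r\le\abs v\le r+1\}$ with $\Sp\times[0,1]$. The Jacobian is comparable to $r^2$, and $w$ is comparable to $w(r)$. Thus \eqref{e.Sobolev} follows from the embedding $H^2\subset L^\infty$ on $\Sp\times[0,1]$ and on $B_1$.

By \eqref{e.commute}, it suffices to prove the first bound in \eqref{e.average} for $j=0$. If $v=ue+z$ with $z\perp e$, then $\uu\le\vv\le\uu\brak z$. Hence $\uu^2w(\abs u)e^{-\abs z^2/4}\lesssim\vv^2w(v)$. By Jensen's inequality and Fubini's theorem,
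\[
    |\bar h|_{0,w}^2\lesssim\int_{\R^3}h^2\vv^2w\left(\int_{-1}^1e^{-\abs v^2(1-\theta^2)/4}\dd\theta\right)\dd v.
\]
The inner integral is at most $C\vv^{-2}$.
\end{proof}

The Cauchy transform commutes with $D^\alpha$ and is bounded on $L^2(\Sigma)$. Iterating the identity $u\,\cC G=\int G\dd y+\cC(yG)$ gives
\begin{equation}\label{e.expansion}
    u^n\,\cC G=\sum_{j=0}^{n-1}u^{n-1-j}\int_\R y^jG\dd y+\cC(y^nG).
\end{equation}
Take $G=\mu_1'$ and $n$ large. We find that $\chi_0\coloneqq\cC\mu_1'$ satisfies
\begin{equation}\label{e.chi0}
    \abs{\partial_u^j\big(\chi_0+u^{-2}\big)}\le C_j\abs u^{-4-j}\qquad\text{for }\abs u\ge1\text{ and }j\ge0.
\end{equation}
Moreover, $\chi_0(0)=1$ and $\Im\chi_0=-\pi u\mu_1$, so $\mu$ is nonresonant.

Adding $\mu\varphi$ to a density adds $\uu^{-3}\zeta[\varphi]$ to $\chi$, where
\[
    \zeta[\varphi]\coloneqq\uu^3\,\cC\big[(\mu_1\bar\varphi)'\big].
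\]
The coefficients of \eqref{e.Q} depend on $\varphi$ only through the linear quantity
\[
    \xi[\varphi]\coloneqq\big(\bar\varphi,\bar\varphi',\zeta[\varphi]\big)\colon\Sigma\to\R^2\times\mathbb C\cong\R^4.
\]

\begin{lemma}\label{l.zeta}
If $\varphi$ is balanced and $w$ is a fixed tempered weight, then, for $j\le s$,
\[
    \abs{\zeta[\varphi]}_{j,b_0}\le C_w\big(\norm\varphi_{j,w}+\norm{\nabla\varphi}_{j,w}\big).
\]
\end{lemma}

\begin{proof}
The moments of $(\mu_1\bar\varphi)'$ in $u$ of orders $0$, $1$, and $2$ are $0$, $-\int\varphi\mu$, and $-2e\cdot\int v\varphi\mu$, so they all vanish. The same is then true of $G\coloneqq D^\alpha(\mu_1\bar\varphi)'$. By \eqref{e.expansion} with $n=4$,
\[
    \uu^4\abs{\cC G}\lesssim\abs{\cC G}+\abs{\int y^3G\dd y}+\abs{\cC(y^4G)}.
\]
Since $m>1$, it follows that $\int_\Sigma\uu^{8-m}\abs{\cC G}^2\lesssim\int_\Sigma\uu^8G^2$. Sum over $\abs\alpha\le j$, and use \eqref{e.average} and the decay of $\mu_1$.
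\end{proof}

\subsection{Upper and lower bounds on the coefficients}

A function $\Phi(e,u,\xi)$ on $\Sigma\times\{\abs\xi\le\delta_0\}$ is called \emph{admissible} if $\Phi(\cdot,\cdot,0)=0$ and $D^\alpha\nabla_\xi^n\Phi$ is bounded and continuous for all $\abs\alpha\le s$ and $n\ge0$. We suppress the arguments $(e,u)$. The next lemma is the precise form of \eqref{e.balance}. Its important feature is that the variation of $W$ decays one power faster than $W$.

\begin{lemma}\label{l.W}
Let $h^\circ\in X^{s+3}$, and let $f^\circ=\mu(1+h^\circ)$ be positive and nonresonant, with coefficient $W^\circ$.
\begin{enumerate}[label=(\roman*)]
\item We have $W^\circ\approx\uu^{-3}$ and $\uu^3W^\circ\in C_b^s(\Sigma)$.
\item There are $\delta_0>0$ and an admissible $\Phi$ with the following property. If $\varphi\in X^s$ and $\abs{\xi[\varphi]}\le\delta_0$ on $\Sigma$, then $f^\circ+\mu\varphi$ is nonresonant and its coefficient is
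\[
    W=W^\circ+\uu^{-4}\,\Phi(\xi[\varphi]).
\]
\item The function $W_0$ is smooth, even, and independent of $e$, and $|\partial_u^jW_0|\le C_j\uu^{-3-j}$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\cK$ is smooth and positive away from $[-k_0^2,0]$. Consider the sector of all $z=x+iy$ with $\abs y<-x$ and $\abs z<k_0^2/2$. Substitute $\kappa=k^2$ and write $\kappa=(\kappa+x)-x$ in the numerator. For $y\ne0$, this gives
\begin{equation}\label{e.sector}
    \cK(z)=\frac{\pi\abs x}{2\abs y}+J(z),\qquad
    J(z)\coloneqq\frac12\log\frac{\abs{k_0^2+z}}{\abs z}+\frac x2\int_{\R\setminus[0,k_0^2]}\frac{\dd\kappa}{\abs{\kappa+z}^2}.
\end{equation}
In the last integral, $\abs{\kappa+z}\gtrsim\abs\kappa+\abs z$. Hence $J$ is smooth in the whole sector, and $\abs{\nabla^jJ}\le C_j\abs z^{-1-j}$.

By Lemma~\ref{l.average}, $h^\circ$ tends to $0$ at infinity, so $\inf(1+h^\circ)>0$. The same lemma shows that $\overline{h^\circ}$ and its $u$-derivative lie in $C_b^s(\Sigma)$, and that $\cC(y^n(F^\circ)')\in H^{s+2}(\Sigma)\subset C_b^s(\Sigma)$ for each $n$. By \eqref{e.expansion} with $n=3$, the function $\uu^2\chi^\circ$ lies in $C_b^s(\Sigma)$ and tends to $-\int f^\circ<0$ as $\abs u\to\infty$, uniformly in $e$.

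Take $\delta_0\le\frac12\inf(1+h^\circ)$. For $\xi=(\xi_1,\xi_2,\zeta)$ with $\abs\xi\le\delta_0$, set
\[
    \bar g=1+\overline{h^\circ}+\xi_1,\qquad q'=\frac{(\overline{h^\circ})'+\xi_2}{\bar g},\qquad\chi=\chi^\circ+\uu^{-3}\zeta.
\]
When $\xi=\xi[\varphi]$, these are the quantities attached to $f^\circ+\mu\varphi$. Choose $u_0\ge1$ so large that, for $\abs u\ge u_0$ and $\abs\xi\le\delta_0$, the point $\chi$ lies in the sector, $\abs\chi\approx u^{-2}$, and $\abs{q'}\le\abs u/2$. For such $u$ and for $\xi=\xi[\varphi]$, we have $\Im\chi=\pi(q'-u)F\ne0$. Therefore \eqref{e.sector} yields
\begin{equation}\label{e.Wtail}
    W=\frac{-\Re\chi}{2\abs u\,(1-q'/u)}+\mu_1\bar g\,J(\chi).
\end{equation}
Regard the right side as a function of $(e,u,\xi)$. The second term and its derivatives decay faster than any power of $u$. The first term is comparable to $\abs u^{-3}$, and it depends on $\xi$ only through $\uu^{-3}\zeta$ and $q'/u$. Hence each of its $\xi$-derivatives of positive order is $O(u^{-4})$, together with the derivatives $D^\alpha$ of order at most $s$.

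For $\abs u\le u_0+1$, nonresonance and compactness keep $\chi^\circ$ at a positive distance from $[-k_0^2,0]$. After decreasing $\delta_0$, the same holds for $\chi$. In this region we use the formula $W=\mu_1\bar g\,\cK(\chi)$, which is smooth in $\xi$. Joining the two formulas by a partition of unity in $u$ proves (i) and (ii). Part (iii) follows from \eqref{e.chi0}, \eqref{e.Wtail}, and the fact that $\chi_0(-u)$ is the complex conjugate of $\chi_0(u)$.
\end{proof}

The eigenvalue asymptotics in the next lemma are due to Strain~\cite{Strain}.

\begin{lemma}\label{l.sigma}
We have $\sigma v=\nu v$, where $\nu$ is a smooth radial function satisfying
\begin{equation}\label{e.nu}
    \nu\approx\frac{\log(2+\abs v)}{\vv^3},\qquad
    \nabla\cdot(\nu v)=4\pi W_0(\abs v),\qquad
    \abs{\nabla^j\nu}\le C_j\nu\vv^{-j}.
\end{equation}
Furthermore,
\begin{equation}\label{e.gradients}
    \nu\abs{\nabla h}^2+\vv^{-3}\abs{Zh}^2\approx\abs{\nabla h}_\sigma^2,
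    \qquad
    \abs{\partial_eh}\lesssim\frac{\brak{e\cdot v}}\vv\abs{Zh}.
\end{equation}
Finally, for every function $\psi$ on $\Sp$,
\begin{equation}\label{e.dual}
    \abs{\int_{\Sp}e\,\psi\dd e}_{\sigma^{-1}}^2\lesssim\int_{\Sp}\uu^3\psi^2\dd e.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\abs v$. The eigenvalues of $\sigma$ on $\R v$ and on $v^\perp$ are
\[
    \nu=4\pi\int_0^1\theta^2W_0(\theta r)\dd\theta=\frac{4\pi}{r^3}\int_0^ru^2W_0\dd u
    \qquad\text{and}\qquad
    2\pi\int_0^1(1-\theta^2)W_0(\theta r)\dd\theta\approx\vv^{-1}.
\]
Together with Lemma~\ref{l.W} and the identity $r\partial_r\nu=4\pi W_0-3\nu$, this gives \eqref{e.nu} and the first part of \eqref{e.gradients}. The second part is trivial for $r\le1$. For $r\ge1$, it follows from $\partial_e=\frac ur\partial_r+r^{-2}(v\times e)\cdot\Omega$. Lastly, the Cauchy--Schwarz inequality gives $(\int\psi\,e\cdot y\dd e)^2\le\abs y_\sigma^2\int\psi^2W_0^{-1}\dd e$ for every $y$, which implies \eqref{e.dual}.
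\end{proof}

\subsection{Coercivity}

The following estimate is also due to Strain. We include a short derivation from the corresponding fact for the Landau operator.

\begin{lemma}\label{l.coercive}
If $h$ is balanced, then
\[
    \cD_\mu(h)\coloneqq\int\big(\abs{\nabla h}_\sigma^2+\vv^2\nu h^2\big)\mu\dd v\lesssim-\int h\,Lh\,\mu\dd v.
\]
\end{lemma}

\begin{proof}
Denote the right side by $I$. With a star indicating evaluation at $v_*$,
\[
    I=\frac12\iint\mathbf B[\mu](\nabla h-\nabla h_*)\cdot(\nabla h-\nabla h_*)\,\mu\mu_*
    =\int\abs{\nabla h}_\sigma^2\mu-\int_\Sigma\mu_1W_0\,(\bar h')^2.
\]
Since $\cK(\chi_0)=W_0/\mu_1\gtrsim1$, the first expression dominates a multiple of the Dirichlet form of the linearized Landau--Coulomb operator. By Guo's coercivity estimate~\cite[Lemma~5 and Corollary~1]{Guo}, that form controls $\int(\vv^{-3}\abs{\nabla h}^2+\vv^{-1}h^2)\mu$ for balanced $h$.

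By the Cauchy--Schwarz inequality, $(\bar h')^2\lesssim\uu^3\,\overline{\vv^{-3}\abs{\nabla h}^2}$. The last term in the formula for $I$ is therefore at most $C\int\vv^{-3}\abs{\nabla h}^2\mu\lesssim I$, and so $\int\abs{\nabla h}_\sigma^2\mu\lesssim I$. Finally, integration by parts gives
\[
    \int\nu\abs v^2h^2\mu=\int\big(4\pi W_0h^2+2\nu h\,v\cdot\nabla h\big)\mu,
\]
and Young's inequality completes the proof.
\end{proof}

\section{Global Weighted Bounds}\label{s.linear}

In this section we prove a version of Theorem~\ref{t.linear} with a source term. Set
\begin{equation}\label{e.barrier}
    \tau\coloneqq1+t,\qquad\Lambda\coloneqq\frac1\tau+\nu,\qquad
    b(t,v)\coloneqq\tau^{1-\eta}\Lambda\,b_0=\tau^{-\eta}(1+\tau\nu)\vv^{-m}.
\end{equation}
The function $b$ is our barrier, and $\Lambda$ is the damping rate it will produce. Since $1+\tau\nu\ge(\tau\nu)^{2\eta}$ and $m+6\eta=2$, we have
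\begin{equation}\label{e.b}
    b\gtrsim\tau^\eta\vv^{-2}
    \qquad\text{and}\qquad
    \tau^{1-\eta}\nu b_0\le b\lesssim\tau^{1-\eta}b_0.
\end{equation}

For $T\in(0,\infty)$, let $\cX_T$ be the space $C([0,T];X^s)\cap L^2(0,T;V^s)$ with the norm
\[
    \norm h_{\cX_T}^2\coloneqq\sup_{t\le T}\norm{h(t)}_{s,b(t)}^2+\sum_{\abs\alpha\le s}\int_0^T\cD(Z^\alpha h)\dd t,
    \qquad
    \cD(\psi)\coloneqq\int\big(\abs{\nabla\psi}_\sigma^2+\Lambda\psi^2\big)b\dd v.
\]
Sources are measured in the norm
\[
    \norm S_{\cY_T}^2\coloneqq\sum_{\abs\alpha\le s}\inf\int_0^T\!\!\int\big(\abs{U_\alpha}_{\sigma^{-1}}^2+\Lambda^{-1}S_\alpha^2\big)b\dd v\dd t,
\]
where the infimum is over all decompositions $Z^\alpha S=\nabla\cdot U_\alpha+S_\alpha$. The choice $U_\alpha=0$ shows that
\[
    \norm S_{\cY_T}^2\le\norm S_{\cY_T^0}^2\coloneqq\int_0^T\tau^{1-\eta}\norm S_{X^s}^2\dd t.
\]

\begin{proposition}\label{p.linear}
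Let $\hin\in X^s$ and $S\in\cY_T$, with $\hin$ and $S(t)$ balanced. The problem $\partial_th=Lh+S$, $h(0)=\hin$, has a unique solution $h\in\cX_T$. It is balanced, and
\[
    \norm h_{\cX_T}\le C_0\big(\norm\hin_{X^s}+\norm S_{\cY_T}\big),
\]
where $C_0$ does not depend on $T$.
\end{proposition}

The proposition rests on two lemmas. The first says that $b$ is a strict barrier for the operator \eqref{e.Q0} outside a compact set.

\begin{lemma}\label{l.barrier}
There are $c,C,R_0>0$ such that
\[
    \partial_tb+Q_0b\le-c\Lambda b+C\tau^{1-\eta}\mathbf 1_{B_{R_0}}.
\]
\end{lemma}

The second says that the nonlocal part of $L$ is negligible in comparison with this damping.

\begin{lemma}\label{l.nonlocal}
For every $\delta>0$, there are $R,C_\delta>0$ such that
\[
    \|\cT\bar h\|_{X^s}\le\delta\big(\norm h_{s,\nu^2b_0}+\norm{\nabla h}_{s,\nu^2b_0}\big)+C_\delta\norm h_{H^s(B_R)}.
\]
\end{lemma}

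We first deduce the proposition and the theorem, and then prove the lemmas.

\subsection{Propagation of the Maxwellian Tail}

\begin{proof}[Proof of Proposition~\ref{p.linear}]
Existence and uniqueness follow from Lemma~\ref{l.solvable} and the comment after it. The solution is balanced because $\hin$, $Lh$, and $S$ are. Write $E\coloneqq\norm\hin_{X^s}^2+\norm S_{\cY_T}^2$.

\medskip\noindent{\bf Step 1: Testing against the barrier.}
Suppose that $\partial_t\psi=L_0\psi+\nabla\cdot U+S_0$. Since $2\psi L_0\psi=L_0(\psi^2)-2\abs{\nabla\psi}_\sigma^2$ and $Q_0$ is the adjoint of $L_0$,
\[
    \frac{\rm d}{{\rm d}t}\int\psi^2b+2\int\abs{\nabla\psi}_\sigma^2b
    =\int\psi^2(\partial_tb+Q_0b)-2\int U\cdot\nabla(\psi b)+2\int S_0\psi b.
\]
As $b$ is radial, $\abs{\nabla b}_\sigma^2=\nu\abs{\nabla b}^2\lesssim\Lambda b^2$. Lemma~\ref{l.barrier} and Young's inequality now give
\begin{equation}\label{e.energy}
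    \frac{\rm d}{{\rm d}t}\int\psi^2b+c\,\cD(\psi)
    \le C\tau^{1-\eta}\norm\psi_{L^2(B_{R_0})}^2+C\int\big(\abs U_{\sigma^{-1}}^2+\Lambda^{-1}S_0^2\big)b.
\end{equation}

\medskip\noindent{\bf Step 2: Derivatives.}
We apply \eqref{e.energy} to $\psi=\partial^\beta\Omega^\gamma h$. The rotation fields commute with $L_0$. The commutator of $\partial^\beta$ and $L_0$, applied to $\Omega^\gamma h$, is a linear combination of terms $\nabla\cdot U+S_0$ with
\[
    U=(\partial^{\beta-\beta_1}\sigma)y,\qquad S_0=-\partial^{\beta-\beta_1}(\nu v)\cdot y,\qquad y=\nabla\partial^{\beta_1}\Omega^\gamma h,\qquad\beta_1<\beta.
\]
By \eqref{e.commute}, \eqref{e.dual}, and Lemma~\ref{l.W}(iii), $\abs U_{\sigma^{-1}}\lesssim\abs y_\sigma$. By \eqref{e.nu}, $\Lambda^{-1}S_0^2\lesssim\nu\abs y^2\lesssim\abs y_\sigma^2$. These terms thus contribute at most $C\cD(\partial^{\beta_1}\Omega^\gamma h)$ to \eqref{e.energy}. Integration in time and induction on $\abs\beta$ yield
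\[
    \norm h_{\cX_T}^2\lesssim E+\|\cT\bar h\|_{\cY_T^0}^2+\int_0^T\tau^{1-\eta}\norm h_{H^s(B_{R_0})}^2\dd t.
\]

\medskip\noindent{\bf Step 3: Absorbing the nonlocal term.}
By \eqref{e.gradients} and \eqref{e.b},
\begin{equation}\label{e.absorb}
    \int_0^T\tau^{1-\eta}\big(\norm h_{s,\nu^2b_0}^2+\norm{\nabla h}_{s,\nu^2b_0}^2\big)\dd t\lesssim\norm h_{\cX_T}^2.
\end{equation}
Lemma~\ref{l.nonlocal} with a small $\delta$ therefore removes the term $\cT\bar h$, at the cost of replacing $R_0$ by a larger radius $R$. For this fixed $R$, the left side of \eqref{e.absorb} controls $\int\tau^{1-\eta}\norm h_{H^{s+1}(B_R)}^2\dd t$. Interpolating $H^s(B_R)$ between $H^{s+1}(B_R)$ and $L^2(B_R)$ and absorbing once more, we obtain
\begin{equation}\label{e.reduced}
    \norm h_{\cX_T}^2\lesssim E+\int_0^T\tau^{1-\eta}\norm h_{L^2(B_R)}^2\dd t\lesssim E+\int_0^T\tau^{1-\eta}\cD_\mu(h)\dd t.
\end{equation}

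\medskip\noindent{\bf Step 4: The compact set.}
Write $S=\nabla\cdot U+S_0$ and test the equation with $h\mu$. By Lemma~\ref{l.coercive},
\[
    \frac{\rm d}{{\rm d}t}\int h^2\mu+c\,\cD_\mu(h)\le C\int\big(\abs U_{\sigma^{-1}}^2+\nu^{-1}S_0^2\big)\mu
    \lesssim\tau^{\eta-1}\int\big(\abs U_{\sigma^{-1}}^2+\Lambda^{-1}S_0^2\big)b.
\]
In particular, $\sup_t\int h^2\mu\lesssim E$. Multiply the inequality by $\tau^{1-\eta}$ and integrate. For any $t_0>0$,
\[
    \int_0^T\tau^{1-\eta}\cD_\mu(h)\dd t\lesssim E+\int_0^T\tau^{-\eta}\!\int h^2\mu\dd v\dd t\lesssim(1+t_0)E+t_0^{-1}\norm h_{\cX_T}^2,
\]
where we used \eqref{e.absorb} for the times $t\ge t_0$. Insert this into \eqref{e.reduced} and take $t_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.linear}]
Apply Proposition~\ref{p.linear} with $S=0$. The first bound follows from $b\ge\tau^{-\eta}b_0$. The second is a case of
\begin{equation}\label{e.sup}
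    \abs{Z^\alpha h(t,v)}\lesssim\vv^{-1}b^{-1/2}\norm h_{\cX_T}\lesssim\tau^{-\eta/2}\norm h_{\cX_T}\qquad(\abs\alpha\le s-2),
\end{equation}
which holds for every $h\in\cX_T$ by \eqref{e.Sobolev} and \eqref{e.b}.
\end{proof}

\subsection{The Barrier Estimate}

\begin{proof}[Proof of Lemma~\ref{l.barrier}]
Since $b$ is radial, Lemma~\ref{l.sigma} gives
\[
    Q_0b=\underbrace{\int_{\Sp}uW_0\,\partial_eb\dd e}_{\rm Term\;I}+\underbrace{4\pi W_0(\abs v)\,b+\nabla\cdot(\nu\nabla b)}_{\rm Term\;II}.
\]
By \eqref{e.nu}, $\abs{\nabla^jb}\lesssim\vv^{-j}b$ for $j\le2$, uniformly in time. Hence $\abs{\rm Term\;II}\lesssim\vv^{-3}b$, which is the size given by scaling.

Term I is larger than this, but its integrand has a sign. For large $\abs v$, we have $v\cdot\nabla\nu=4\pi W_0-3\nu\le0$. It follows that, for every $e$,
\[
    u\,\partial_eb=\frac{u^2}{\abs v^2}\,v\cdot\nabla b\le-m\,\frac{u^2}{\vv^2}\,b.
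\]
Since $\int_{\Sp}u^2W_0\dd e=\nu\abs v^2$, we conclude that
\[
    Q_0b\le-m\nu b+C\vv^{-3}b.
\]
After increasing $C$, this also holds for bounded $v$. Next, $\partial_tb=-\eta\tau^{-1}b+\tau^{-\eta}\nu b_0\le-\eta\tau^{-1}b+\nu b$. Therefore
\[
    \partial_tb+Q_0b\le-\Big(\frac\eta\tau+(m-1)\nu-C\vv^{-3}\Big)b.
\]
Because of the logarithm in \eqref{e.nu}, $C\vv^{-3}\le\frac12(m-1)\nu$ outside some ball $B_{R_0}$. Inside that ball, $b\lesssim\tau^{1-\eta}$.
\end{proof}

\subsection{The Nonlocal Contributions}

The following lemma shows that a derivative under $\cR^*$ costs no regularity and gains one power of $u$.

\begin{lemma}\label{l.back}
For all $\Psi$,
\begin{equation}\label{e.back}
    \norm{\cR^*\Psi}_{X^s}\lesssim\abs\Psi_{s,b_0}
    \qquad\text{and}\qquad
    \norm{\cR^*(\Psi')}_{X^s}\lesssim\abs{\uu^{-1}\Psi}_{s,b_0}.
\end{equation}
Consequently,
\begin{equation}\label{e.T}
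    \norm{\cT\Psi}_{X^s}\lesssim\abs{\uu^{-3}\Psi}_{s,b_0}+\abs{\uu^{-4}\Psi'}_{s,b_0}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.commute}, it is enough to prove \eqref{e.back} with $s$ replaced by $0$. Choose $a\in(2-m,1)$. By the Cauchy--Schwarz inequality and \eqref{e.scaling}, $\abs{\cR^*\Psi}^2\lesssim\vv^{-a}\cR^*(\uu^a\Psi^2)$. Using \eqref{e.scaling} again,
\begin{equation}\label{e.back0}
    \int\abs{\cR^*\Psi}^2b_0\dd v\lesssim\int_\Sigma\uu^a\Psi^2\,\cR\vv^{-m-a}\lesssim\int_\Sigma\uu^{2-m}\Psi^2=\abs\Psi_{0,b_0}^2.
\end{equation}

If $\psi\in C_c^\infty(B_R)$, then $\cR\psi$ is supported in $\{\abs u<R\}$, and $\int\psi\,\cR^*(\Psi')=-\int_\Sigma\Psi\,(\cR\psi)'$. By \eqref{e.Plancherel},
\[
    \int_{B_R}\abs{\cR^*(\Psi')}^2\dd v\le8\pi^2\int_{\abs u<R}\Psi^2\dd u\dd e.
\]
Multiply by $-\partial_R\brak R^{-m}\ge0$ and integrate over $R>0$. This gives the second bound in \eqref{e.back}.

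Finally, \eqref{e.T} follows from \eqref{e.back}, Lemma~\ref{l.W}(iii), and the identity
\[
    \cT\Psi=\cR^*\big[(uW_0\Psi-W_0\Psi')'\big]-\cR^*\big[(uW_0)'\Psi\big].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.nonlocal}]
Let $w\coloneqq\vv^{-6}b_0$, and apply \eqref{e.T} to $\Psi=\bar h$. By \eqref{e.average}, the first term is at most $C\norm h_{s,w}$. For $\rho\ge1$, the part of the second term where $\abs u\ge\rho$ is at most $C\rho^{-1}\norm{\nabla h}_{s,w}$.

For $\abs u\le\rho$, we use the identity $\mu_1(\bar\psi'-u\bar\psi)=(\cR(\mu\psi))'$. With \eqref{e.Plancherel} and \eqref{e.average}, it gives $\int_{\abs u\le\rho}|\bar\psi'|^2\le C_\rho\norm\psi_{0,w}^2$. Take $\psi=Z^\alpha h$ and recall \eqref{e.commute}. Altogether,
\[
    \|\cT\bar h\|_{X^s}\le C\rho^{-1}\norm{\nabla h}_{s,w}+C_\rho\norm h_{s,w}.
\]
By \eqref{e.nu}, $w\lesssim\nu^2b_0/\log^2(2+\abs v)$. We first choose $\rho$ large, and then choose $R$ so large that $C_\rho^2w\le\delta^2\nu^2b_0$ outside $B_R$.
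\end{proof}

\section{Global Existence of Classical Solutions}\label{s.global}

The proof of Theorem~\ref{t.global} has four steps. Step~1 places the nonlinear coefficients in a Banach algebra, and Step~2 estimates the operators built from them. Step~3 is a contraction argument based on Proposition~\ref{p.linear}. Step~4 derives the rate of convergence from the $H$-theorem. All constants are independent of $T$.

\subsection*{Step 1: An Algebra of Coefficients}

For functions on $[0,T]\times\Sigma$, define
\[
    \norm\Psi_{\cM_T}\coloneqq\sum_{\abs\alpha\le s-3}\ \sup_{[0,T]\times\Sigma}\uu b^{1/2}\abs{D^\alpha\Psi}+\left(\int_0^T\abs\Psi_{s,\nu b}^2\dd t\right)^{1/2}.
\]
By \eqref{e.b}, this norm controls $\sup\abs{D^\alpha\Psi}$ for $\abs\alpha\le s-3$, and
\begin{equation}\label{e.M}
    \int_0^T\tau^{1-\eta}\abs{\uu^{-3}\Psi}_{s,b_0}^2\dd t\lesssim\norm\Psi_{\cM_T}^2.
\end{equation}

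\begin{lemma}\label{l.algebra}\
\begin{enumerate}[label=(\roman*)]
\item If $\varphi\in\cX_T$ is balanced, then $\norm{\xi[\varphi]}_{\cM_T}\lesssim\norm\varphi_{\cX_T}$.
\item Let $\Phi$ be admissible and let $\delta$ be small. If $\xi^1,\xi^2$ have norm at most $\delta$ in $\cM_T$, then
\[
    \norm{\Phi(\xi^1)-\Phi(\xi^2)}_{\cM_T}\le C\norm{\xi^1-\xi^2}_{\cM_T}.
\]
If in addition $\nabla_\xi\Phi$ vanishes at $\xi=0$, then $C$ may be replaced by $C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we claim that at each time
\[
    \abs{\xi[\varphi]}_{s-1,b}\lesssim\norm\varphi_{s,b}
    \qquad\text{and}\qquad
    \abs{\xi[\varphi]}_{s,\nu b}\lesssim\norm\varphi_{s,\nu b}+\norm{\nabla\varphi}_{s,\nu b}.
\]
For $\bar\varphi$ and $\bar\varphi'$, this is \eqref{e.average}. For $\zeta[\varphi]$, it follows from Lemma~\ref{l.zeta} with $w=\nu^2b_0$ and from $\tau^{1-\eta}\nu^2b_0\le\nu b\lesssim b\lesssim\tau^{1-\eta}b_0$. Now (i) follows from \eqref{e.Sobolev} and \eqref{e.gradients}.

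Since $s\ge5$, in any product of derivatives of total order at most $s$, at most one factor has order greater than $s-3$. Hence $\cM_T$ is an algebra. It is also stable under multiplication by $C_b^s(\Sigma)$. By the chain rule and the same observation, $\norm{\Phi(\xi)}_{\cM_T}\lesssim\norm\xi_{\cM_T}$ for small $\xi$; the terms in which no derivative falls on $\xi$ are $O(\abs\xi)$ because $\Phi$ vanishes at $\xi=0$. Apply this bound to the admissible function $\nabla_\xi\Phi-\nabla_\xi\Phi(0)$, and write
\[
    \Phi(\xi^1)-\Phi(\xi^2)=(\xi^1-\xi^2)\cdot\int_0^1\nabla_\xi\Phi\big(\xi^2+\theta(\xi^1-\xi^2)\big)\dd\theta.
\]
This proves (ii).
\end{proof}

\subsection*{Step 2: Bilinear Estimates}

\begin{lemma}\label{l.bilinear}
The following estimates hold:
\begin{align}
    \norm{\cA(\uu^{-4}\Psi,h)}_{\cY_T}+\norm{\cB(\uu^{-3}\Psi,h)}_{\cY_T^0}&\lesssim\norm\Psi_{\cM_T}\norm h_{\cX_T},\label{e.AB}\\
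    \norm{\cT\Psi}_{\cY_T^0}&\lesssim\norm\Psi_{\cM_T}+\norm{\Psi'}_{\cM_T},\label{e.T2}\\
    \norm{\cR^*\big[(u-\partial_u)(\uu^{-4}\Psi)\big]}_{\cY_T^0}&\lesssim\norm\Psi_{\cM_T},\label{e.R2}\\
    \norm{hS}_{\cY_T^0}&\lesssim\norm h_{\cX_T}\norm S_{\cY_T^0}.\label{e.product}
\end{align}
\end{lemma}

\begin{proof}
Estimates \eqref{e.T2} and \eqref{e.R2} follow from Lemma~\ref{l.back} and \eqref{e.M}.

For \eqref{e.product}, expand $Z^\alpha(hS)$ into terms $Z^{\alpha_1}h\,Z^{\alpha_2}S$. If $\abs{\alpha_1}\le s-2$, use \eqref{e.sup}. Otherwise $\abs{\alpha_2}\le1$. Then \eqref{e.Sobolev} and \eqref{e.b} give $b_0\abs{Z^{\alpha_2}S}^2\lesssim\vv^{-2}\norm S_{X^s}^2\lesssim b\norm S_{X^s}^2$, which suffices.

We turn to \eqref{e.AB}, and normalize $\norm\Psi_{\cM_T}=\norm h_{\cX_T}=1$. By \eqref{e.Leibniz}, applying $Z^\alpha$ produces terms
\[
    \cA(\uu^{-4}\Psi_1,h_1)=\nabla\cdot U\qquad\text{and}\qquad\cB(\uu^{-3}\Psi_1,h_1)=S_0,
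\]
where, for some $j\le s$, we have $\abs{\Psi_1}\lesssim\sum_{\abs{\alpha_1}\le j}\abs{D^{\alpha_1}\Psi}$ and $h_1=Z^{\alpha_2}h$ with $\abs{\alpha_2}\le s-j$. By \eqref{e.gradients} and \eqref{e.dual},
\begin{equation}\label{e.US}
    \abs U_{\sigma^{-1}}^2\lesssim\vv^{-2}\abs{Zh_1}^2\,\cR^*\big(\uu^{-3}\Psi_1^2\big),
    \qquad
    \abs{S_0}\lesssim\vv^{-1}\abs{Zh_1}\,\cR^*\big(\uu^{-2}\abs{\Psi_1}\big).
\end{equation}

Suppose first that $j\le s-3$. By \eqref{e.b},
\[
    \abs{\Psi_1}\lesssim\uu^{-1}b^{-1/2}\lesssim\min\big\{1,\ \tau^{(\eta-1)/2}\uu^{(m+1)/2}\big\}.
\]
Use the first alternative for $U$ and the second for $S_0$. By \eqref{e.scaling} with $a=3$ and with $a=(3-m)/2<1$,
\[
    \abs U_{\sigma^{-1}}^2\lesssim\vv^{-3}\abs{Zh_1}^2,
    \qquad
    \frac{S_0^2}\Lambda\lesssim\frac{\tau^{\eta-1}\vv^{m-5}}\Lambda\abs{Zh_1}^2=\frac{\vv^{-5}}b\abs{Zh_1}^2\lesssim\vv^{-3}\abs{Zh_1}^2.
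\]
Both are at most $C\abs{\nabla h_1}_\sigma^2$, whose integral against $b\dd v\dd t$ is bounded.

Suppose now that $j\ge s-2$. Then $Zh_1$ involves at most $3\le s-2$ derivatives, so \eqref{e.sup} gives $b\abs{Zh_1}^2\lesssim\vv^{-2}$ and $\abs{Zh_1}\lesssim1$. By \eqref{e.US}, \eqref{e.scaling}, and \eqref{e.b},
\[
    \int\abs U_{\sigma^{-1}}^2b\dd v\lesssim\int\vv^{-4}\cR^*\big(\uu^{-3}\Psi_1^2\big)\dd v\lesssim\int_\Sigma\uu^{-5}\Psi_1^2\lesssim\abs\Psi_{s,\nu b}^2.
\]
Since $\uu\le\vv$, we also have $\abs{S_0}\lesssim\cR^*(\uu^{-3}\abs{\Psi_1})$. By \eqref{e.back0} and \eqref{e.M}, $\int_0^T\tau^{1-\eta}\int S_0^2b_0\dd v\dd t\lesssim1$.
\end{proof}

\subsection*{Step 3: The Fixed Point}

\begin{proof}[Proof of Theorem~\ref{t.global}, except for \eqref{e.rate}]
Let $K_\delta$ be the set of balanced $h\in\cX_T$ with $\norm h_{\cX_T}\le\delta$. Let $\delta$ be small and $h\in K_\delta$. Then $\abs h\le\frac12$ by \eqref{e.sup}. By Lemma~\ref{l.algebra}(i), we may apply Lemma~\ref{l.W} with $h^\circ=0$. Thus $\mu(1+h)$ is positive and nonresonant, and $W=W_0+\uu^{-4}\vartheta$ with $\vartheta=\Phi(\xi[h])$. Comparing \eqref{e.Q} and \eqref{e.L}, we find
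\[
    N(h)\coloneqq\cQ(h)-Lh=\cA(\uu^{-4}\vartheta,h)-\cB(\uu^{-3}\vartheta_1,h)+h\,\cT\bar h+(1+h)\Gamma_2,
\]
where
\[
    \vartheta_1\coloneqq u\uu^{-1}\vartheta+\uu^3Wq',
    \qquad
    \Gamma_2\coloneqq\cT(q-\bar h)+\cR^*\big[(u-\partial_u)(\uu^{-4}\vartheta q')\big].
\]
The quantities $\vartheta$ and $\vartheta_1$ are admissible functions of $\xi[h]$. So are
\[
    q-\bar h=\log(1+\bar h)-\bar h,\qquad(q-\bar h)'=-\frac{\bar h\bar h'}{1+\bar h},\qquad\text{and}\qquad\vartheta q',
\]
and these three vanish to second order at $\xi=0$. Lemmas~\ref{l.algebra} and~\ref{l.bilinear} therefore give
\[
    \norm{N(h_1)-N(h_2)}_{\cY_T}\le C_1\delta\norm{h_1-h_2}_{\cX_T}\qquad\text{for }h_1,h_2\in K_\delta.
\]
Moreover, $N(0)=0$ and $N(h)$ is balanced.

Fix $\delta$ with $C_0C_1\delta\le\frac12$, and let $\eps_0\le\delta/(4C_0)$. Map $h\in K_\delta$ to the solution of $\partial_t\tilde h=L\tilde h+N(h)$ with $\tilde h(0)=\hin$. By Proposition~\ref{p.linear}, this map is a contraction of $K_\delta$. Its fixed point solves $\partial_th=\cQ(h)$ and satisfies
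\[
    \norm h_{\cX_T}\le2C_0\eps\le\delta/2.
\]
By Lemmas~\ref{l.average} and~\ref{l.zeta}, $h$ and $\xi[h]$ are continuous in time with values in $C_b^3(\R^3)$ and $C_b^2(\Sigma)$, respectively. Hence $\cQ(h)$ is continuous, and $f=\mu(1+h)$ is a regular solution. The bound \eqref{e.pointwise} follows from \eqref{e.sup}.

Let $\mu(1+h_1)$ be another regular solution on $[0,T]$. Then $h_1$ is balanced, and $T_1\mapsto\norm{h_1}_{\cX_{T_1}}$ is continuous, with limit at most $\delta/2$ as $T_1\to0$. As long as this norm is at most $\delta$, the contraction property gives $h_1=h$ on $[0,T_1]$, so the norm is in fact at most $\delta/2$. By continuity, $h_1=h$ on $[0,T]$.
\end{proof}

\subsection*{Step 4: Convergence to Equilibrium}

We combine the $H$-theorem with the time--velocity splitting of Caflisch~\cite{Caflisch}, which Strain used for the linearized equation.

\begin{proof}[Proof of \eqref{e.rate}]
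Let $\phi\coloneqq\log g$ and $H(t)\coloneqq\int(g\log g-g+1)\mu\dd v$. Since $\abs h\le C\eps$, we have $H\approx\int h^2\mu$. We also have $f\approx\mu$ and $\cK(\chi)=W/F\approx\cK(\chi_0)$. As $\mathbf B[f](v-v_*)=0$,
\[
    \frac{{\rm d}H}{{\rm d}t}=-\frac12\iint\mathbf B[f](\nabla\phi-\nabla\phi_*)\cdot(\nabla\phi-\nabla\phi_*)\,ff_*\le c\int\phi\,L\phi\,\mu.
\]
Let $P$ be the orthogonal projection in $L^2(\mu)$ onto the span of $1,v_i,\abs v^2$. The last integral is unchanged if $\phi$ is replaced by $\phi-P\phi$. Since $Ph=0$,
\[
    \phi-P\phi=h+(\mathrm{Id}-P)(\phi-h),\qquad\abs{\phi-h}\lesssim\eps\abs h.
\]
The projection $P$ is bounded on $L^2(\vv^2\nu\mu)$. After decreasing $\eps_0$, Lemma~\ref{l.coercive} gives, for every $R\ge3$,
\[
    \frac{{\rm d}H}{{\rm d}t}\le-c\int\vv^2\nu h^2\mu\le-c\,\frac{\log R}R\int_{B_R}h^2\mu\le-c\,\frac{\log R}R\Big(H-C\eps^2e^{-R^2/4}\Big).
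\]
Hence $H(t)\lesssim\eps^2\big(e^{-ct(\log R)/R}+e^{-R^2/4}\big)$. Choose $R=3+(t\log(2+t))^{1/3}$.
\end{proof}

\section{Local Existence for Large Data}\label{s.local}

We freeze the diffusion at the initial time. By Lemma~\ref{l.back}, every term that is not small is then of lower order.

\begin{proof}[Proof of Theorem~\ref{t.local}]
Let $h^\circ=\hin$ and $T\le1$. We look for $h=h^\circ+\varphi$, where $\varphi(0)=0$ and $\varphi$ belongs to the set $K_\delta$ of Section~\ref{s.global}. On this time interval $b\approx b_0$ and $\cY_T^0=L^2(0,T;X^s)$, with equivalent norms. Also $\norm{h^\circ}_{\cX_T}\lesssim1$. For small $\delta$, the density $\mu(1+h)$ is positive and nonresonant. By Lemma~\ref{l.W},
\[
    W=W^\circ+\uu^{-4}\vartheta,\qquad Wq'=W^\circ(q^\circ)'+\uu^{-3}\vartheta_2,
\]
where $\vartheta$ and $\vartheta_2$ are admissible functions of $\xi[\varphi]$. Write
\begin{gather*}
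    \cQ(h)=\cA(W^\circ,\varphi)+\cA(W^\circ,h^\circ)+\cA(\uu^{-4}\vartheta,\varphi)+\cE(\varphi),\\
    \cE(\varphi)\coloneqq\cA(\uu^{-4}\vartheta,h^\circ)-\cB(uW+Wq',h)+(1+h)\Gamma.
\end{gather*}

We claim that $\cE\colon K_\delta\to L^2(0,T;X^s)$ is bounded and Lipschitz, uniformly in $T\le1$. By Lemma~\ref{l.algebra}, the maps $\varphi\mapsto\vartheta,\vartheta_2\in\cM_T$ are Lipschitz. It thus suffices to make three observations.
\begin{itemize}[leftmargin=*]
\item With $\Psi=\uu^{-4}\vartheta$, we have
\[
    \cA(\Psi,h^\circ)=\cR^*(\Psi\,e\otimes e):\nabla^2h^\circ+\cR^*(e\Psi')\cdot\nabla h^\circ.
\]
By \eqref{e.back}, \eqref{e.M}, and \eqref{e.product}, its norm is at most $C\norm\vartheta_{\cM_T}$.

\item The coefficient $uW+Wq'$ is the sum of $\uu^{-2}$ times a fixed element of $C_b^s(\Sigma)$ and of $\uu^{-3}(u\uu^{-1}\vartheta+\vartheta_2)$. The first part is handled by \eqref{e.drift} in the appendix, and the second by \eqref{e.AB}.

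\item By \eqref{e.back}, $\norm{\cR^*[(u-\partial_u)\Psi]}_{X^s}\lesssim\abs{\uu\Psi}_{s,b_0}$. For $\Psi=W^\circ(q^\circ)'$, the right side is finite by \eqref{e.average}. For $\Psi=\uu^{-3}\vartheta_2$, it is at most $C\abs{\vartheta_2}_{s,\nu b}$. This controls $\Gamma$, and \eqref{e.product} controls $h\Gamma$.
\end{itemize}

The iteration must preserve balance. Let $p_1,\dots,p_5$ be the functions $1,v_i,\abs v^2$, and choose $\psi_i\in C_c^\infty(\R^3)$ with $\int\psi_ip_j\mu=\delta_{ij}$. Define
\[
    M\varphi\coloneqq-\sum_{j=1}^5\psi_j\int\cA(W^\circ,\varphi)\,p_j\,\mu\dd v.
\]
Then $M\colon V^s\to X^s$ is bounded, and $\cA(W^\circ,\varphi)+M\varphi$ is balanced for every $\varphi$. Given $\varphi\in K_\delta$, use Lemma~\ref{l.solvable} to solve
\[
    \partial_t\tilde\varphi=\cA(W^\circ,\tilde\varphi)+M\tilde\varphi+\big[\cQ(h^\circ+\varphi)-\cA(W^\circ,\varphi)-M\varphi\big],\qquad\tilde\varphi(0)=0.
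\]
The right side is balanced, so $\tilde\varphi$ is balanced. The bracket is the sum of three terms. The term $\cA(W^\circ,h^\circ)$ has norm $O(T^{1/2})$ in $\cY_T$, by \eqref{e.Leibniz} and \eqref{e.dual}. The term $\cA(\uu^{-4}\vartheta,\varphi)$ has norm $O(\delta^2)$ and Lipschitz constant $O(\delta)$ in $\cY_T$, by \eqref{e.AB}. The term $\cE(\varphi)-M\varphi$ has norm and Lipschitz constant $O(T^{1/2})$ in $L^1(0,T;X^s)$, by the claim.

Hence $\norm{\tilde\varphi}_{\cX_T}\le C(\delta^2+T^{1/2})$, and the map $\varphi\mapsto\tilde\varphi$ has Lipschitz constant at most $C(\delta+T^{1/2})$. For $\delta$ small and then $T$ small, it is a contraction from $K_\delta$ into $K_{\delta/2}$. Its fixed point solves $\partial_th=\cQ(h)$. Classical regularity and uniqueness follow as in Step~3 of Section~\ref{s.global}.
\end{proof}

\appendix

\section{Solvability of the Linear Problems}\label{a.linear}

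We use the following form of a theorem of J.-L.~Lions~\cite[Chapter~XVIII, \S3]{DL}. Let $V\subset X$ be separable Hilbert spaces, with dense and continuous inclusion. Let $a$ be a bounded bilinear form on $V$ such that $a(h,h)\ge c\norm h_V^2-C\norm h_X^2$. For initial data in $X$ and a source in $L^2(0,T;V')$, the associated evolution equation has a unique solution in $C([0,T];X)\cap L^2(0,T;V)$, and this solution satisfies the energy identity. By approximation, the same holds with an additional source in $L^1(0,T;X)$.

\begin{lemma}\label{l.solvable}
Suppose that $\widetilde W\approx\uu^{-3}$, that $\uu^3\widetilde W\in C_b^s(\Sigma)$, and that $M\colon V^s\to X^s$ is linear and bounded. Let $0<T\le T_0<\infty$. For $\hin\in X^s$, $S_1\in\cY_T$, and $S_2\in L^1(0,T;X^s)$, the problem
\[
    \partial_th=\cA(\widetilde W,h)+Mh+S_1+S_2,\qquad h(0)=\hin,
\]
has a unique solution $h\in\cX_T$, and
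\[
    \norm h_{\cX_T}\le C\big(\norm\hin_{X^s}+\norm{S_1}_{\cY_T}+\norm{S_2}_{L^1(0,T;X^s)}\big).
\]
The constant may depend on $\widetilde W$, $M$, and $T_0$, but not on $T$.
\end{lemma}

\begin{proof}
On $[0,T_0]$, we have $b\approx b_0$ and $\Lambda\approx1$. Suppose first that $M=0$. The matrix $A\coloneqq\cR^*(\widetilde We\otimes e)$ is comparable to $\sigma$. Lions's theorem, applied to $a(h,\psi)=\int A\nabla h\cdot\nabla(b_0\psi)$ on $V^0\subset X^0$, gives the statement with $s$ replaced by $0$.

Each field $\partial_i$ or $\Omega_i$ generates a group of translations or rotations. For group parameters of size at most $1$, these maps change $b_0$ and $\sigma$ by bounded factors, and the corresponding difference quotients of $\widetilde W$ are $O(\uu^{-3})$. A difference quotient of $h$ therefore solves the same equation, with the difference quotients of the data, and with an additional source $\nabla\cdot U$. By \eqref{e.dual}, $\iint\abs U_{\sigma^{-1}}^2b_0\lesssim\norm h_{L^2(0,T;V^0)}^2$. In the limit, $\partial_ih$ and $\Omega_ih$ solve the differentiated equations given by \eqref{e.Leibniz} and satisfy the estimate. Repeating this argument $s$ times proves the lemma for $M=0$.

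In general, $\norm{Mh}_{L^1(I;X^s)}\le C\abs I^{1/2}\norm h_{L^2(I;V^s)}$ for every time interval $I$. A contraction argument on finitely many short intervals completes the proof.
\end{proof}

To apply the lemma to $L$, note that $|\int\uu^{-2}\Psi\,\partial_eh\dd e|\lesssim\sup\abs\Psi\,\abs{\nabla h}_\sigma$ by the Cauchy--Schwarz inequality. With \eqref{e.Leibniz}, this gives
\begin{equation}\label{e.drift}
    \norm{\cB(\uu^{-2}\Psi,h)}_{X^s}\lesssim\norm\Psi_{C_b^s(\Sigma)}\norm h_{V^s}.
\end{equation}
Thus $L=\cA(W_0,\cdot)+M$, where $Mh\coloneqq-\cB(uW_0,h)+\cT\bar h$ is bounded from $V^s$ to $X^s$ by \eqref{e.drift} and Lemma~\ref{l.nonlocal}. The functions $b/b_0$ and $\mu/b_0$ are smooth, and they and their first derivatives are bounded on finite time intervals. The energy identities used in Section~\ref{s.linear} are therefore valid for the solution given by the lemma.

\end{document}
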